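# The number of components of a random real algebraic hypersurface: variance and a central limit theorem with sharp exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b_d$ be the number of connected components of a Kostlan random hypersurface of degree $d$ in $\mathbb{RP}^n$, where $n\ge2$. We prove that $\operatorname{Var}b_d$ is asymptotic to a positive multiple of $d^{n/2}$ and that $b_d$ satisfies a central limit theorem. The Kolmogorov distance to the Gaussian law is $d^{-n/4+o(1)}$.

## 1. Introduction

Fix $n\ge2$. The Kostlan polynomial of degree $d$ is
$$P_d(x)=\sum_{|\alpha|=d}a_\alpha\sqrt{d!/\alpha!}\;x^\alpha,\qquad x\in\mathbb R^{n+1},$$
with independent standard Gaussian $a_\alpha$. Let $b_d$ be the number of connected components of $\{P_d=0\}\subset\mathbb{RP}^n$. It is the basic quantity in the random version of Hilbert's sixteenth problem. For $n=2$ it counts the ovals of a random plane curve, plus one pseudoline if $d$ is odd.

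### Previous results

Gayet and Welschinger [GW] proved $\mathbb Eb_d\asymp d^{n/2}$. Nazarov and Sodin proved a law of large numbers [NS1]. For invariant ensembles on the two-dimensional sphere they also proved a variance lower bound with a small unspecified positive exponent [NS2].

Variance asymptotics and central limit theorems are known for local statistics of the Kostlan ensemble, such as the number of roots when $n=1$ [Da, AL] and the volume of the zero set [AADL].

The component count is not local. Beliaev, McAuley and Muirhead [BMM] proved a central limit theorem for it for stationary fields on $\mathbb R^n$. Further limit theorems for non-local functionals of such fields appear in [Mc, CLSX]. These results include the local scaling limit of $P_d$, but they do not determine the fluctuations of $b_d$. The scaling limit describes only small patches of $\mathbb{RP}^n$, and one must also control the components that cross between patches.

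To my knowledge, neither the order of $\operatorname{Var}b_d$ nor a limit law was known for any $n\ge2$.

### Result

Write $\mathrm d_K(Y)$ for the Kolmogorov distance between $(Y-\mathbb EY)/\sqrt{\operatorname{Var}Y}$ and a standard Gaussian.

**Theorem 1.** Let $n\ge2$, and let $\sigma_n>0$ be the constant in (A) below. As $d\to\infty$,
$$\operatorname{Var}b_d\sim\sigma_n^2\operatorname{vol}(\mathbb{RP}^n)\,d^{n/2}.$$
Moreover, there are $c,C>0$ depending only on $n$ such that, for large $d$,
$$c\,d^{-n/4}\le \mathrm d_K(b_d)\le
\begin{cases}(\log d)^C\,d^{-1/2},&n=2,\\ \exp\big(C(\log d)^{0.95}\big)\,d^{-n/4},&n\ge3.\end{cases}$$

### Method

We start from the idea of Wang, Lu and Liu [WLL], who treated real roots of Weyl polynomials. One truncates a white-noise representation to obtain a field with a very short range of dependence. Transversality then shows that the count is *exactly* unchanged with high probability.

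For roots, this produces a sum of locally dependent variables. For components it does not, because a local change can merge two large components. We bound the probability of such a merger at scale $r$, on average, by $r^{-n/2}d^{o(1)}$ (Theorem 6). The proof adapts the Aizenman–Kesten–Newman argument [AKN, GGR, Ce] and, for $n\ge3$, adds an isoperimetric bootstrap. The exponent $n/2$ is just enough for Stein's method to give the sharp power of $d$. Two-arm estimates were earlier combined with Stein's method by Chatterjee and Sen [CS].

### Results used

The Bargmann–Fock field on $\mathbb R^n$ is
$$\Psi(u)=e^{-|u|^2/2}\sum_{\alpha\in\mathbb N_0^n}a_\alpha u^\alpha/\sqrt{\alpha!}.$$
Its covariance is $e^{-|u-v|^2/2}$. Besides classical tools, we use three theorems.

**(A)** [BMM, Theorems 1.2 and 1.3, Corollary 1.7] Let $\nu(U)$ be the number of components of $\{\Psi=0\}$ contained in $U$. For $U=(-R,R)^n$ and $R\to\infty$, we have $\operatorname{Var}\nu(U)/(2R)^n\to\sigma_n^2>0$ and $\mathbb E\nu(U)^3=O(R^{3n})$.

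**(B)** [BMW, Theorem 1.5] Let $n=2$, and fix a spherical cap smaller than a hemisphere. For large $d$, every spherical rectangle of bounded aspect ratio in the cap is crossed lengthwise by $\{P_d\ne0\}$ with probability bounded below. By symmetry the same holds for $\{P_d<0\}$.

**(C)** [DRRV, Theorem 1.7(i)] For $\Psi$ on $\mathbb R^3$ there are $\ell,L>0$ such that $\{\Psi=\ell\}\cap(\mathbb R^2\times[0,L])$ almost surely has an unbounded component.

## 2. A finite-range model

### Conventions

The degree $d$ is always large. Constants $c,C$ depend only on $n$ and may change from line to line. Put
$$\lambda=\log d,\qquad m=\lambda^{0.55},\qquad 
\Gamma=\begin{cases}\lambda^C,&n=2,\\ \exp(C\lambda^{0.95}),&n\ge3.\end{cases}$$
The constant in $\Gamma$ may also change. A quantity is *negligible* if it is $O(d^{-k})$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

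Let $S\subset\mathbb R^{n+1}$ be the sphere of radius $\sqrt d$, and let $M=S/\{\pm1\}$. Balls $B(x,r)\subset M$ are closed. Fix a maximal $1$-separated set $J\subset M$ and write $J(x,r)=J\cap B(x,r)$.

A *section* is a function on $S$ with $u(-x)=(-1)^du(x)$. On a ball of radius at most $\sqrt d/2$ we choose a lift to $S$ and treat sections as functions. The choice affects only a global sign. The *nodal domains* of $u$ are the components of $M\setminus\{u=0\}$. Let $N(U;u)$ count those contained in $U$, and put $N(u)=N(M;u)$.

The section $f(x)=P_d(x/\sqrt d)$ has covariance $\cos^d(\operatorname{dist}(x,y)/\sqrt d)$. Almost surely its zero set $Z$ is smooth, and
$$N(f)=b_d+\mathbf 1_{d\text{ even}}\le Cd^n.\tag{1}$$
Indeed, with $\mathbb Z/2$ coefficients, duality gives
$$N(f)=\dim H_n(M,Z)=1+\dim\ker\big(H_{n-1}(Z)\to H_{n-1}(M)\big).$$
At most one component is homologically nontrivial, since two would intersect, and the classes add up to $d$ mod $2$. This proves the equality. The inequality is the Milnor–Thom bound [Mi].

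The *chart at $x$* is $u\mapsto(x+u)/\sqrt{1+|u|^2/d}$, for $u\perp x$. It sends lines to geodesics, and its metric tensor is $I+O(|u|^2/d)$. By orthogonal invariance, in any such chart
$$f(u)=(1+|u|^2/d)^{-d/2}\sum_{\alpha\in\mathbb N_0^n}a_\alpha c_{|\alpha|}\frac{u^\alpha}{\sqrt{\alpha!}},\qquad c_k^2=\prod_{0\le i<k}(1-i/d),\tag{2}$$
with independent standard Gaussian $a_\alpha$.

We need three standard facts (compare [NS1, WLL]).

**Lemma 2.**

(a) Let $u$ be a smooth centred Gaussian field on a union of at most $d^C$ unit balls. If its derivatives of order at most $n+2$ have variance $O(v^2)$, then $\|u\|_{C^2}\le v\lambda$ w.o.p.

(b) Let $u$ be $f$ or $\Psi$ on a union of $V\le d^C$ unit balls, and let $0<\tau<1$. The probability that $\max(|u|,|\nabla u|)<\tau$ somewhere is at most $CV\lambda^n\tau$ plus a negligible term.

(c) Let $u,v$ be smooth sections with $\max(|u|,|\nabla u|)\ge\tau$ and $\|u-v\|_{C^1}\le\varepsilon\le\tau/4$. Then an isotopy moving points by at most $2\varepsilon/\tau$ carries the nodal domains of $u$ to those of $v$, preserving signs. The same holds in a Euclidean ball, at distance at least $1$ from its boundary.

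*Proof.* Part (a) follows from Sobolev's inequality and Gaussian concentration on each ball.

For (b), assume $\|u\|_{C^2}\le\lambda$ and take a net of mesh $\tau/\lambda$. The event forces $\max(|u|,|\nabla u|)\le2\tau$ at a net point. At each point this has probability $O(\tau^{n+1})$, since $(u,\nabla u)$ is standard Gaussian.

For (c), put $u_t=u+t(v-u)$. Use the flow of $-\theta(u_t)(v-u)\nabla u_t/|\nabla u_t|^2$, where $\theta$ is an even cutoff equal to $1$ near $0$ and supported in $[-\tau/2,\tau/2]$. ∎

**Proposition 3.** One can couple $f$ with $g=\sum_{j\in J}X_j$, where the $X_j$ are independent smooth centred Gaussian sections and $X_j$ is supported in $B(j,m)$, so that the following hold.

1. On each lifted ball, the covariance $\kappa(x,y)$ of $g$ is nonnegative and differs negligibly from that of $f$. It vanishes when $\operatorname{dist}(x,y)>2m$.
2. W.o.p., $\max_j\|X_j\|_\infty\le\lambda$, $\|\nabla g\|_\infty\le\lambda$ and $\|f-g\|_{C^1}\le1/d$.
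3. W.o.p., an isotopy moving points by at most $1$ carries the nodal domains of $f$ to those of $g$, preserving signs.
4. W.o.p., $g$ is *regular*: for every $j\in J$, at most $\lambda^C$ components of $B(j,2)\setminus\{g=0\}$ meet $B(j,1)$.

*Proof.* Let $\mathcal W$ be real white noise on the unit sphere of $\mathbb C^{n+1}$, with its uniform probability measure. For $\hat x=x/\sqrt d$ put
$$q_x(w)=\sqrt{2\tbinom{n+d}{n}}\;\operatorname{Re}\big((\hat x\cdot w)^d\big).$$
Unitary invariance and $\int|w_1|^{2d}=\binom{n+d}n^{-1}$ give $\langle q_x,q_y\rangle=(\hat x\cdot\hat y)^d$. We may therefore take $f(x)=\mathcal W(q_x)$.

The function $\delta(x,w)=\sqrt d\arccos|\hat x\cdot w|$ is the rescaled Fubini–Study distance. It extends the distance on $M$, and $|\hat x\cdot w|^d\le e^{-\delta^2/2}$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
$$\tilde q_x=q_x\,\chi(6\delta(x,\cdot)/m).$$
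The $x$-derivatives of $\tilde q_x$ of any fixed order have bounded $L^2$ norm, because those of $q_x$ do. The derivatives of $q_x-\tilde q_x$ are $O(d^Ce^{-m^2/300})$.

Partition the complex sphere into sets $S_j$ according to the nearest point of $J$. Let $\chi_j$ be the section equal to $\chi(\operatorname{dist}(\cdot,j)/m)$ near a lift of $j$. With new independent standard Gaussians $\zeta_j$, set
$$X_j(x)=\mathcal W(\tilde q_x\mathbf 1_{S_j})+\eta\zeta_j\chi_j(x),\qquad\eta=\exp(-\lambda^{1.08}).$$
These sections are independent and have the required supports. Also
$$\kappa(x,y)=\langle\tilde q_x,\tilde q_y\rangle+\eta^2\sum_j\chi_j(x)\chi_j(y).$$
The first term is at least $-\exp(-c\lambda^{1.1})$ and vanishes beyond distance $m/3$. The second is nonnegative, and is at least $\eta^2$ within distance $m/3$. This proves item 1.

Put $\varepsilon=\exp(-\lambda^{1.06})$ and $\tau=\exp(-\lambda^{1.04})$. By Lemma 2(a,b), w.o.p.
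$$\|f-g\|_{C^1}\le\varepsilon\qquad\text{and}\qquad\max(|f|,|\nabla f|)\ge\tau\ \text{ everywhere}.$$
Items 2 and 3 follow from Lemma 2(a,c).

For item 4 we use low-degree approximation, in the spirit of [DL]. In the chart at $j$, let $p$ be the sum in (2) truncated at degree $\lceil\lambda^2\rceil$. W.o.p. all $|a_\alpha|$ with $|\alpha|\le d$ are at most $\lambda$, and then the discarded tail is at most $e^{-\lambda^2}$ on $B(j,2)$. Thus $|g-\omega p|\le2\varepsilon$ there, where $\omega\in[e^{-5},1]$ is the prefactor in (2).

Where $|g|<\tau/4$ we have $|\nabla g|\ge\tau/2$. So gradient ascent of $|g|$ joins each point of $B(j,1)\setminus\{g=0\}$ to the set $B(j,2)\cap\{|p|\ge\tau/8\}$ by a zero-free path of length at most $1/2$. This set contains no zero of $g$, and it has at most $\lambda^C$ components by [Mi]. ∎

For regular $g$ and $t\ge1$, covering by unit balls gives:
$$\text{if }U\supset B(y,t+3),\text{ at most }\lambda^Ct^n\text{ components of }U\setminus\{g=0\}\text{ meet }B(y,t).\tag{3}$$

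By Bulinskaya's lemma, $N(g)$ is almost surely finite. Define
$$F=\min(N(g),d^{n+1}).$$
The truncation is inactive when $g$ is regular. By (1) and Proposition 3, $F=b_d+\mathbf 1_{d\text{ even}}$ w.o.p., and both sides are polynomially bounded. Their means and variances therefore differ negligibly. It suffices to prove Theorem 1 for $F$ (compare [WLL, Lemma 2.5]).

## 3. Resampling and pivotal events

Let $u,v$ agree outside a compact subset $K$ of the interior of a ball $D$. Call them *$D$-equivalent* if they join the same pairs of points of $\partial D$ by zero-free paths in $D$.

**Lemma 4.** If $u,v$ are $D$-equivalent, then they are $D'$-equivalent for every ball $D'\supset D$. If they also have finitely many nodal domains, then $N(U;u)-N(U;v)$ is the same for all $U\supset D$.

*Proof.* Take a zero-free path for $u$ with endpoints outside $\operatorname{int}D$. Only finitely many of its excursions into $D$ reach $K$. Each can be replaced by a zero-free path for $v$ in $D$, and the same holds with $u,v$ exchanged. This proves the first claim.

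It also shows that the nodal domains of $u$ and $v$ not contained in $\operatorname{int}D$ correspond bijectively, with equal traces outside $\operatorname{int}D$. These domains cancel in the difference. ∎

Whether or not $u,v$ are equivalent, they have the same nodal domains disjoint from $K$. So by (3), if $u,v$ are regular and agree outside $B(j,m)$, then
$$|N(U;u)-N(U;v)|\le\lambda^C\quad\text{for every }U.\tag{4}$$

Set $r_0=100\lambda$ and $r_*=\sqrt d/1000$, and let $r\in[r_0,r_*]$. Let $(X_j')$ be an independent copy of $(X_j)$, and put $g^j=g-X_j+X_j'$. Let $E_j(r)$ be the event that $g$ and $g^j$ are not $B(j,r)$-equivalent. It decreases in $r$, and it depends only on the pairs $(X_i,X_i')$ with $i\in J(j,r+m)$.

We compare resampling with monotone shifts. Put $a=1/\lambda$ if $n=2$, and $a=\lambda^{0.4}$ if $n\ge3$. Call $h$ *admissible at $j$* if
$$h=\sum_{i\in J(j,\lambda/2)}\gamma_i\,\kappa(\cdot,i),\qquad \gamma_i\ge0,\qquad\|h\|^2:=\operatorname{Var}\sum_i\gamma_ig(i)\in(0,a^2].$$
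Such an $h$ is nonnegative and supported in the interior of $B_j:=B(j,\lambda)$.

Let $\operatorname{Piv}_j(r,h)$ be the event that some two points of $\partial B(j,r)$ are joined in $B(j,r)\cap\{g+h>0\}$ but not in $B(j,r)\cap\{g>0\}$. Define
$$p_j(r)=\sup_{h\text{ admissible at }j}\mathbb P(\operatorname{Piv}_j(r,h)),\qquad Q(r)=\sup_x\sum_{j\in J(x,r)}p_j(r).$$

**Lemma 5.** $\mathbb P(E_j(r))\le\lambda^Cp_j(r)$, up to a negligible term.

*Proof.* The function $h=2\lambda^{-n-1}\sum_{i\in J(j,m+1)}\kappa(\cdot,i)$ is admissible. Since $\kappa\ge1/2$ within distance $1$, we have $h\ge\lambda^{-n-1}$ on $B(j,m)$.

Each field $g-X_j+X_j\cos\theta+X'_j\sin\theta$ has the law of $g$. Divide $[0,\pi/2]$ into $O(\lambda^{n+2})$ steps of length at most $\lambda^{-n-2}/2$. W.o.p., any two consecutive fields $u,v$ satisfy $|u-v|\le h$.

Suppose none of these fields, and none of their negatives, lies in $\operatorname{Piv}_j(r,h)$. Boundary points joined in $\{u>0\}$ are then joined in $\{v+h>0\}$, and hence in $\{v>0\}$. The same holds with $u,v$ exchanged, and for negative paths. So consecutive fields are equivalent, and $E_j(r)$ fails. A union bound finishes the proof. ∎

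## 4. The two-arm estimate

**Theorem 6.** For $r_0\le r\le r_*$ we have $Q(r)\le\Gamma r^{n/2}$. Consequently,
$$\sup_x\sum_{j\in J(x,r)}\mathbb P(E_j(r))\le\Gamma r^{n/2},\qquad\sum_{j\in J}\mathbb P(E_j(r))\le\Gamma d^{n/2}r^{-n/2}.\tag{5}$$

The bounds (5) follow from the first assertion by Lemma 5 and a covering argument.

For the rest of this section fix $x\in M$ and $r\in[r_0/5,r_*/5]$, and put $D=B(x,4r)$. A *crossing cluster* is a component of $D\cap\{g>0\}$ meeting both $B(x,2r)$ and $\partial D$. Let $K$ be the number of crossing clusters. For each such cluster $\mathcal C$ put
$$|\mathcal C|=\#\{j\in J(x,r):B_j\cap\mathcal C\neq\emptyset\}.$$

### 4.1 An Aizenman–Kesten–Newman inequality

**Lemma 7.** For any event $\mathcal E$ of overwhelming probability,
$$\sum_{j\in J(x,r)}p_j(5r)\le1+\Gamma\,\mathbb E\Big[\mathbf 1_{\mathcal E}\sum_{\mathcal C}\sqrt{|\mathcal C|}\Big].$$

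*Proof.* Split $J(x,r)$ into $\lambda^C$ classes, each $3\lambda$-separated. Fix a class $J'$, and an admissible $h_j$ for each $j\in J'$.

Let $\xi_j=\sum_i\gamma_ig(i)/\|h_j\|$, where $\gamma_i$ are the coefficients of $h_j$. The $\xi_j$ are independent standard Gaussians, and
$$g=g_0+\sum_{j\in J'}\xi_j\,h_j/\|h_j\|$$
with $g_0$ independent of $(\xi_j)$.

An *arm* is a component of $\{g>0\}\cap(D\setminus\operatorname{int}B(x,2r))$ that meets both boundary spheres. Arms depend only on $g_0$. Let $\mathcal G$ be the event that there are at most $d^n$ arms. It holds when $g$ is regular, since each arm meets $\partial B(x,3r)$. Condition on $g_0$ and assume $\mathcal G$.

*Step 1: pivotal events and $K$.* Crossing clusters correspond to classes of arms under connection in $D\cap\{g>0\}$. Hence $K\le d^n$, and $K$ is nonincreasing in each $\xi_j$.

If $\operatorname{Piv}_j(5r,h_j)$ occurs, adding $h_j$ creates a new positive connection in $D$ between two points of $\partial D$. This follows from the excursion argument of Lemma 4, since $D\subset B(j,5r)$. The new path visits $B_j$, so its endpoints lie in distinct crossing clusters of $g$. Thus $K$ strictly decreases.

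Fix the other coordinates and view $K$ as a function of $\xi_j$. With $\varphi$ the standard Gaussian density, integration by parts gives
$$\mathbb E[-\xi_jK]\ge\sum_{z\text{ a jump of }K}\varphi(z).$$
The pivotal event requires a jump $z\in[\xi_j,\xi_j+a]$. If $|y|\le m$ and $0\le z-y\le a$, then $\varphi(y)\le e^{am+a^2/2}\varphi(z)$. Since $ae^{am+a^2/2}\le\Gamma$, we obtain
$$\mathbb P(\operatorname{Piv}_j(5r,h_j)\mid g_0)\le\Gamma\,\mathbb E[-\xi_jK\mid g_0]+\mathbb P(|\xi_j|>m).\tag{6}$$
The last term is negligible.

*Step 2: summing over clusters.* Let $K_j$ count the crossing clusters that meet $B_j$. Then $K-K_j$ does not depend on $\xi_j$, so we may replace $K$ by $K_j$ in (6). Moreover,
$$\sum_{j\in J'}\xi_jK_j=\sum_{\mathcal C}\ \sum_{j\in J':\,B_j\cap\mathcal C\ne\emptyset}\xi_j.\tag{7}$$

Explore the cluster of a given arm as follows. Delete the interiors of all unrevealed balls $B_j$, $j\in J'$, and take the positive component of the arm in what remains of $D$. If it meets an unrevealed ball, reveal $\xi_j$ for the first such ball and repeat. The process reveals exactly the balls met by the cluster.

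Each choice depends only on $g_0$ and the values already revealed. So the revealed values, extended by fresh Gaussians after the process stops, form an independent standard Gaussian sequence. W.o.p., for every arm and every $k\le d^n$, the $k$th partial sum has modulus at most $\lambda\sqrt k$. On this event (7) has modulus at most $\lambda\sum_{\mathcal C}\sqrt{|\mathcal C|}$.

On $\mathcal G$, the quantity (7) has polynomially bounded $L^2$ norm. Exceptional events, including $\mathcal E^c$, therefore contribute negligibly. Now sum (6) over $j$, integrate over $g_0$, and sum over the classes. ∎

### 4.2 Proof of Theorem 6 for $n=2$

For regular $g$, (3) gives $\sum_{\mathcal C}|\mathcal C|\le\lambda^Cr^2$. Hence $\sum_{\mathcal C}\sqrt{|\mathcal C|}\le\lambda^Cr\sqrt K$. By Lemma 7 it suffices to show
$$\mathbb E[K\mathbf 1_{g\text{ regular}}]\le\lambda^C.\tag{8}$$

Let $\mathcal A$ be the annulus around $x$ with radii $2.5r$ and $3.5r$. By (B) and the Gaussian FKG inequality [Pi], with probability at least $c$ the field $f$ has a negative circuit around $x$ between radii $2.8r$ and $3.2r$. By item 3 of Proposition 3, $\{g>0\}$ crosses $\mathcal A$ with probability at most $1-c$.

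Assume $g$ is regular. In each crossing cluster choose a simple path across the annulus with radii $2r$ and $4r$, and number these paths cyclically. By (3), a ball $B(j,m)$ that meets $\mathcal A$ meets at most $H=\lceil\lambda^C\rceil$ of them. By planarity, the paths it meets are cyclically consecutive.

If $K\ge kH$, then no such ball meets two of the paths numbered $H,2H,\dots,kH$. These paths give $k$ crossings of $\mathcal A$ certified by disjoint sets of the independent variables $X_j$. The van den Berg–Kesten–Reimer inequality, valid for infinite product spaces and several events [AGH], yields
$$\mathbb P(K\ge kH,\ g\text{ regular})\le(1-c)^k.$$
This proves (8). ∎

### 4.3 Long positive paths for $n\ge3$

Put
$$A=\lambda^{0.05},\qquad s=\lambda^{0.6},\qquad t=\lambda^{2n+3}.$$
We first transfer (C) to macroscopic distances in $M$. This is possible because the sphere contains flat two-dimensional tori.

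**Lemma 8.** Fix the chart at a point $o$, and a unit vector $e$ in it. For $|y|\le5t$ there are events $\mathcal S_y$, of probability at least $c$, with the following properties.

- On $\mathcal S_y$, a path in $\{g>0\}$ joins $B(y,C)$ to distance $\sqrt d/20$ from $y$.
- The events are independent for any family of points whose $e$-coordinates are $10m$-separated.

*Proof.* Identify $\mathbb R^{n+1}$ with $\mathbb C\times\mathbb C\times\mathbb R^{n-3}$ so that $o=\sqrt{d/2}\,(1,1,0)$ and $e=(1,-1,0)/\sqrt2$. Write the point with chart coordinate $y$ as
$$(z_1,z_2,w)=(R\cos\theta\,e^{i\alpha},\ R\sin\theta\,e^{i\beta},\ w).$$
Then $|z_1|=\sqrt{d/2}+(y\cdot e)/\sqrt2+o(1)$. On $\Pi=[-\sqrt d/10,\sqrt d/10]^2\times[0,L]$ define
$$\Theta(b)=\Big(R\cos(\theta+b_3/R)\,e^{i(\alpha+b_1/|z_1|)},\ R\sin(\theta+b_3/R)\,e^{i(\beta+b_2/|z_2|)},\ w\Big).$$
Let $\mathcal S_y$ be the event that $\{g\circ\Theta>0\}$ joins $[-1,1]^2\times[0,L]$ to the lateral boundary of $\Pi$. The first property is then immediate.

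On $\Theta(\Pi)$, the modulus of the first coordinate stays within $L$ of $|z_1|$. So points with $10m$-separated $e$-coordinates give images more than $2m$ apart. This proves independence.

It remains to bound the probability. Direct computation gives $|\Theta(b)-\Theta(b')|\ge|b-b'|/2$ on $\Pi$, and
$$|\Theta(b)-\Theta(b')|^2=|b-b'|^2+O(\lambda^C/\sqrt d)\qquad\text{if }|b-b'|\le\lambda.$$
The covariance of $f$ is $(1-|x-x'|^2/2d)^d$. Hence the covariances of $g\circ\Theta$ and of $\Psi$ on $\mathbb R^3$ differ by $O(\lambda^C/\sqrt d)$ within distance $\lambda$, and negligibly beyond it.

Let $\Sigma_1,\Sigma_2$ be the two covariance matrices on a $\lambda^{-2}$-net of $\Pi$. Summing rows gives $\|\Sigma_1-\Sigma_2\|_{\rm op}\le\lambda^C/\sqrt d$. Couple the two vectors as $\Sigma_1^{1/2}\zeta$ and $\Sigma_2^{1/2}\zeta$, with $\zeta$ standard Gaussian. By [Bh, Theorem X.1.1],
$$\|\Sigma_1^{1/2}-\Sigma_2^{1/2}\|_{\rm op}^2\le\|\Sigma_1-\Sigma_2\|_{\rm op}.$$
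So w.o.p. the vectors differ by at most $d^{-1/5}$ in each coordinate.

Extend the coupling to the two fields. Their gradients are $O(\lambda)$ w.o.p., so $\sup_\Pi|g\circ\Theta-\Psi|<\ell/2$ w.o.p. By (C) and stationarity, $\{\Psi>\ell/2\}$ contains the required path with probability bounded below. ∎

Call a point $z$ *good* if both of the following hold:

- (i) $g>-A$ on $B(z,2s)$;
- (ii) a path in $\{g>0\}$ joins $B(z,s)$ to distance $\sqrt d/40$ from $z$.

**Lemma 9.** W.o.p., for every $o\in J$ and either lift, each of the intervals $[t/4,t/2]$ and $[3t,4t]$ contains a radius $\rho$ such that every point of $\partial B(o,\rho)$ is good.

*Proof.* It suffices to treat one $o$, one lift and one interval, on the event $\|\nabla g\|_\infty\le\lambda$. Let $k=\lceil\lambda^2\rceil$. If the claim fails, there are $k+(3k)^n$ bad points on spheres whose radii are $\lambda^2$-separated. Either $k$ of them violate (i), or $(3k)^n$ of them violate (ii).

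In the first case, $g\le-A/2$ at $k$ points of a fixed $\lambda^{-2}$-net of $B(o,5t)$, and these points are more than $2m$ apart. By independence and a union bound, this has probability at most
$$(\lambda^Ce^{-A^2/10})^k\le e^{-k}.$$

In the second case, replace each point by a nearest point of $J$. The new points lie in distinct cubes of a grid of side $\lambda$ in the chart. In some coordinate direction $e$ they therefore occupy at least $3k$ grid intervals. So $k$ of them have $\lambda$-separated $e$-coordinates.

For each of these $k$ points $j$, all the events $\mathcal S_{j+10mle}$ with integer $0\le l\le s/(30m)$ fail. All these events are independent by Lemma 8. Since $s/m=\lambda^{0.05}$, the probability is at most
$$n\big(\lambda^C(1-c)^{s/(30m)}\big)^k\le ne^{-k}.$$
Both bounds are negligible. ∎

### 4.4 Proof of Theorem 6 for $n\ge3$

We show that
$$Q(5r)\le\Gamma\big(r^{n/2}+r^{-1/6}Q(r)\big),\qquad100t\le r\le r_*/5.\tag{9}$$
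This implies the theorem. For $r\le5^{3n}\cdot100t$, use the trivial bound $Q(r)\le Cr^n$. For larger $r$, apply (9) $3n$ times and then use the trivial bound.

Let $\mathcal E$ be the event that $g$ is regular and the conclusion of Lemma 9 holds. We work on $\mathcal E$. Put $B'=B(x,3r/2)$. The good spheres of radius at most $t/2$ show that every point of $B'$ is within distance $t$ of a crossing cluster.

Let $\mathcal D$ be the set of points of $B'$ that are within distance $2t$ of two distinct crossing clusters.

*Step 1: isoperimetry.* We claim that
$$\sum_{\mathcal C}\sqrt{|\mathcal C|}\le\lambda^C\big(r^{n/2}+r^{-1/6}\operatorname{vol}\mathcal D\big).\tag{10}$$
On $B'$ define
$$u_{\mathcal C}=\min\big(1,(2-\operatorname{dist}(\cdot,\mathcal C)/t)_+\big).$$
By (3), at most $\lambda^C$ of these functions are nonzero at any point. Hence at most $\lambda^C$ of them are nonzero on more than half of $B'$. Those clusters contribute at most $\lambda^Cr^{n/2}$.

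Take any other cluster with $|\mathcal C|>0$, and let $v=\operatorname{vol}\{u_{\mathcal C}=1\}$. We have $v\ge c|\mathcal C|$. We also have $v\ge cr$, because $\mathcal C$ joins $B(x,r+\lambda)$ to $\partial D$. Since $1-1/n\ge1/2+1/6$, the Sobolev–Poincaré inequality on $B'$ gives
$$\sqrt{|\mathcal C|}\le Cr^{-1/6}v^{1-1/n}\le Cr^{-1/6}\int_{B'}|\nabla u_{\mathcal C}|.$$
The gradient is at most $1$, and it vanishes almost everywhere outside $\{t<\operatorname{dist}(\cdot,\mathcal C)<2t\}$. Each point of that set is within $t$ of another crossing cluster, so it lies in $\mathcal D$. Summing over clusters and using the overlap bound proves (10).

*Step 2: points of $\mathcal D$ give pivotal events.* Let $y\in\mathcal D$ be within $2t$ of $\mathcal C_1\neq\mathcal C_2$. Take a good sphere of radius in $[3t,4t]$ around a point of $J$ nearest to $y$. Both clusters meet this sphere.

Consider the points of the sphere at distance less than $2s$ from $\mathcal C_1$, and those at distance less than $2s$ from some other crossing cluster. These two open sets are nonempty, and they cover the sphere by (ii). The sphere is connected, so they share a point $z$. Thus $B(z,2s)$ contains points $y_1,y_2$ of two distinct crossing clusters.

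Let $j,i_1,i_2\in J$ be nearest to $z,y_1,y_2$. Let $I$ consist of the points of $J$ within distance $3$ of the geodesic segment $[i_1,i_2]$, and set
$$h=4A\sum_{i\in I}\kappa(\cdot,i).$$
We have $|I|\le Cs$ and $\sum_{i'\in I}\kappa(i,i')\le C$. Hence $\|h\|^2\le CA^2s\le a^2$, and $h$ is admissible at $j$.

On the segment $[y_1,y_2]$ we have $h\ge2A$, and $g>-A$ by (i). So adding $h$ joins the two clusters. Following each of them to $\partial B(j,r)$, and noting that $B(j,r)\subset D$, we see that $\operatorname{Piv}_j(r,h)$ occurs.

Here $j\in J(x,2r)$ is within $5t$ of $y$. For each $j$, the function $h$ belongs to a deterministic list of at most $\lambda^C$ functions, indexed by $(i_1,i_2)$. Therefore
$$\mathbb E[\mathbf 1_{\mathcal E}\operatorname{vol}\mathcal D]\le\lambda^C\sum_{j\in J(x,2r)}p_j(r)\le\lambda^CQ(r).$$
Combine this with (10) and Lemma 7, and cover a ball of radius $5r$ by boundedly many balls of radius $r$. This proves (9). ∎

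## 5. The variance

Let $\rho=\lfloor d^\beta\rfloor$, where $\beta=\beta(n)>0$ is small. Take the Voronoi cells of a maximal $\rho^2$-separated subset of $M$. In the chart at its centre, each cell is a convex polytope lying between the balls of radii $\rho^2/3$ and $2\rho^2$.

In each such chart place a grid of open cubes of side $2\rho$, separated by gaps of width $\lambda$. Keep the cubes that lie in the polytope at distance at least $\lambda$ from its boundary. We obtain sets $U_1,\dots,U_q\subset M$, more than $2m$ apart, with
$$q(2\rho)^n\sim\operatorname{vol}M=\operatorname{vol}(\mathbb{RP}^n)\,d^{n/2}.\tag{11}$$
For all but $O(d^{n/2}\rho^{-1/2})$ points $j\in J$, the ball $B(j,\sqrt\rho)$ lies in some $U_i$. The variables $F_i=\min(N(U_i;g),d^{n+1})$ are independent.

*The remainder.* Consider $F-\sum_iF_i$ and resample $X_j$. If $g$ and $g^j$ are regular, this quantity changes by at most $\lambda^C$, as in (4). By Lemma 4 it does not change if, in addition, $B(j,\sqrt\rho)$ lies in some $U_i$ and $E_j(\sqrt\rho)$ fails. The Efron–Stein inequality and (5) give
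$$\operatorname{Var}\Big(F-\sum_iF_i\Big)\le\Gamma d^{n/2}\big(\rho^{-1/2}+\rho^{-n/4}\big)=o(d^{n/2}).\tag{12}$$

*One cube.* In the chart containing $U_i$, couple $f$ and $\Psi$ by using the same coefficients in (2). We have $0\le1-c_k\le k^2/d$, and the weights $e^{-|u|^2}u^{2\alpha}/\alpha!$ form a product Poisson law. For $|u|\le3\rho^2$, the ratio of the two prefactors differs from $1$ by $O(\rho^C/d)$ in $C^{n+2}$. Polynomial bounds on Poisson moments then show that the derivatives of $f-\Psi$ up to order $n+2$ have variance $O(\rho^C/d^2)$ there.

For small $\beta$, Lemma 2(a) and Proposition 3 give $\|g-\Psi\|_{C^1}\le d^{-3/4}$ on this ball w.o.p. Apply Lemma 2(b,c) to $\Psi$ with $\tau=d^{-1/4}$. Bounded nodal domains correspond bijectively to compact zero components, through their outer boundaries. So, outside an event of probability at most $\lambda^C\rho^{2n}d^{-1/4}$,
$$\nu(U_i^-)\le F_i\le\nu(U_i^+),$$
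where $U_i^\pm$ is the cube enlarged or shrunk by $3d^{-1/2}$.

A component counted by $\nu(U_i^+)$ but not by $\nu(U_i^-)$ has a point in $U_i^+\setminus U_i^-$ where some coordinate is extremal. At that point $\Psi$ and $n-1$ of its partial derivatives vanish. By Kac–Rice, the expected number of such points is $O(\rho^{n-1}d^{-1/2})$. Hence, for small $\beta$,
$$\mathbb P(F_i\ne\nu(U_i))\le d^{-1/5}.$$

By (3) and (A), both variables have $L^3$ norm at most $\lambda^C\rho^n$. Hölder's inequality gives
$$\|F_i-\nu(U_i)\|_{L^2}\le\lambda^C\rho^nd^{-1/30}\to0,$$
again for small $\beta$. By (A), $\operatorname{Var}F_i=(\sigma_n^2+o(1))(2\rho)^n$ uniformly in $i$. Together with (11) and (12), this proves
$$\sigma^2:=\operatorname{Var}F\sim\sigma_n^2\operatorname{vol}(\mathbb{RP}^n)\,d^{n/2}.\tag{13}$$

## 6. Normal approximation

Order $J$, and view $F$ as a function of $X=(X_j)$. Let $X^j$, $X^{<j}$ and $X^{\le j}$ be obtained by replacing the indicated coordinates with those of $X'$. Define
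$$\Delta_j=F(X)-F(X^j),\qquad\tilde\Delta_j=F(X^{<j})-F(X^{\le j}),$$
$$T=\tfrac12\sum_j\Delta_j\tilde\Delta_j,\qquad T'=\tfrac12\sum_j\Delta_j|\tilde\Delta_j|.$$
The next lemma is a Kolmogorov-distance form of Chatterjee's method [Ch, LP], using a monotonicity argument from [SZ]. We include the proof.

**Lemma 10.** $\mathrm d_K(F)\le\sigma^{-2}\big(\sqrt{\operatorname{Var}T}+4\sqrt{\operatorname{Var}T'}\big)$.

*Proof.* Swapping $X_j$ and $X_j'$ changes the signs of $\Delta_j$ and $\tilde\Delta_j$. Thus $\mathbb ET'=0$. Since $\sum_j\tilde\Delta_j=F(X)-F(X')$, the same swap gives, for bounded $G$,
$$\operatorname{Cov}(G,F)=\tfrac12\sum_j\mathbb E\big[(G(X)-G(X^j))\tilde\Delta_j\big].\tag{14}$$
In particular, $\mathbb ET=\sigma^2$.

Put $W=(F-\mathbb EF)/\sigma$ and $W^j=W(X^j)$. Let $\Phi$ be the standard Gaussian distribution function, and let $\phi$ be the bounded solution of
$$\phi'(w)-w\phi(w)=\mathbf 1_{w\le z}-\Phi(z).$$
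By [CGS, Lemma 2.3], $|\phi'|\le1$, and $w\phi(w)$ is nondecreasing with modulus at most $1$. So $\phi'$ is the difference of two nondecreasing functions whose sum $\psi$ satisfies $|\psi|\le2$. Consequently,
$$\big|\phi(W)-\phi(W^j)-\phi'(W)\Delta_j/\sigma\big|\le\big(\psi(W)-\psi(W^j)\big)\Delta_j/\sigma.$$
Use (14) with $G=\phi(W)$, and swap $X_j,X_j'$ once more in the error term. This gives
$$\big|\mathbb E[W\phi(W)]-\sigma^{-2}\mathbb E[\phi'(W)T]\big|\le2\sigma^{-2}\mathbb E[\psi(W)T']\le4\sigma^{-2}\mathbb E|T'|.$$
Hence $|\mathbb P(W\le z)-\Phi(z)|\le\mathbb E|1-T/\sigma^2|+4\sigma^{-2}\mathbb E|T'|$, which proves the lemma. ∎

**Lemma 11.** $\operatorname{Var}T+\operatorname{Var}T'\le\Gamma d^{n/2}$.

*Proof.* We treat $T$; the argument for $T'$ is identical.

Let $r_k=2^kr_0$ for $0\le k\le k_*$, where $r_{k_*}\in(r_*/2,r_*]$. Put $V_{j,k}=B(j,r_k)$ and $V_{j,k_*+1}=M$. Define $Y_{j,k}$ like $\Delta_j\tilde\Delta_j$, with two changes: use $N(V_{j,k};\cdot)$ in place of $F$, and truncate both factors at the bound in (4). Put $Z_{j,k}=Y_{j,k+1}-Y_{j,k}$. W.o.p.,
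$$2T=\sum_jY_{j,0}+\sum_{k=0}^{k_*}\sum_jZ_{j,k}.$$
Both sides are polynomially bounded, and $k_*\le C\lambda$. So it suffices to bound the variance of each sum over $j$.

For $k\le k_*$, the variable $Y_{j,k}$ depends only on the coordinates in $J(j,r_k+m)$. In particular,
$$\operatorname{Var}\sum_jY_{j,0}\le\lambda^Cd^{n/2}.$$

Let $E^*_{j,l}$ be the union of $E_j(r_l)$ and the corresponding event for the pair $(X^{<j},X^{\le j})$. Put $\pi_{j,l}=\mathbb P(E^*_{j,l})$, so that $\pi_{j,l}\le2\mathbb P(E_j(r_l))$. By Lemma 4,
$$|Z_{j,k}|\le\lambda^C\mathbf 1_{E^*_{j,l}}\qquad\text{for every }l\le k.$$

The covariance of $Z_{i,k}$ and $Z_{j,k}$ vanishes unless $\operatorname{dist}(i,j)\le Cr_k$. For $k=k_*$ this condition always holds. Pairs at distance less than $3r_0$ contribute at most $\lambda^Cd^{n/2}$.

For any other contributing pair, let $l\le k$ be maximal with $3r_l\le\operatorname{dist}(i,j)$. Then $\operatorname{dist}(i,j)\le Cr_l$, and the events $E^*_{i,l}$ and $E^*_{j,l}$ are independent. Thus
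$$|\operatorname{Cov}(Z_{i,k},Z_{j,k})|\le\lambda^C\pi_{i,l}\,\pi_{j,l}.$$
For each $l$, the two bounds in (5) give
$$\sum_{i\in J}\pi_{i,l}\sum_{j\in J(i,Cr_l)}\pi_{j,l}\le\Gamma\,d^{n/2}r_l^{-n/2}\cdot r_l^{n/2}=\Gamma d^{n/2}.$$
Summing over the $O(\lambda)$ values of $l$ completes the proof. ∎

**Proof of Theorem 1.** The variance asymptotic is (13). Lemmas 10 and 11, together with (13), give $\mathrm d_K(F)\le\Gamma d^{-n/4}$.

For the lower bound, Chebyshev's inequality puts mass at least $3/4$ on at most $4\sigma+1$ integers. So $F$ has an atom of mass at least $c/\sigma$. The Gaussian law is continuous, so $\mathrm d_K(F)\ge c\,d^{-n/4}$.

As noted at the end of Section 2, these conclusions transfer from $F$ to $b_d$. ∎

The theorem determines the exponent in the rate of convergence. It leaves open whether the subpolynomial factor in the upper bound can be removed.
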